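\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\diam}{\operatorname{diam}}

\title{On diffusions in media with critically percolating pockets of large diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a random walk on $\Z^d$, $d\ge 11$, whose diffusivity is of order $1/\varepsilon$ in
pockets formed by the clusters of Bernoulli percolation with parameter $p\le p_c$. Near the threshold,
the effective diffusivity is shown to be of order $|\log(p_c-p+\varepsilon)|$. This establishes the
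mean-field critical behavior predicted for the random superconducting network. At the threshold, the
process obtained as $\varepsilon\downarrow0$ (de Gennes' termite) is superdiffusive. We prove that,
for almost every medium, it converges to a Brownian motion under a deterministic normalization of
order $\sqrt{t\log t}$.
\end{abstract}

\section{Introduction.} \label{intro}

Let each nearest-neighbor edge $\{x,y\}$ of $\Z^d$ be open ($\omega_{xy}=1$) with probability $p$ and
closed ($\omega_{xy}=0$) otherwise, independently of the other edges. Let $X^\varepsilon_t$ be the
process that starts at the origin and has the generator $M+\varepsilon^{-1}L$, where
\begin{equation}\label{operators}
Mu(x)=\frac12\sum_{y\sim x}(u(y)-u(x)),\qquad Lu(x)=\frac12\sum_{y\sim x}\omega_{xy}(u(y)-u(x)).
\end{equation}
The open clusters, isolated sites included, will be called pockets. We assume that $p$ does not exceed
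the percolation threshold $p_c$. In the dimensions considered here, all the pockets are then finite.

Freidlin, Koralov and Wentzell \cite{FKW} studied generators of this form in the continuum, for
finitely many smooth and separated pockets. They proved that, as $\varepsilon\downarrow0$, each pocket
turns into a single state of a limiting process. On the lattice, the corresponding limit is a Markov
chain $Y_t$ on the set of pockets. In a composite material, however, the pockets are numerous, and the
basic question is what happens to transport when they are about to connect. We answer this question in
high dimension. We show that the effective diffusivity diverges logarithmically as
$(p,\varepsilon)\to(p_c,0)$, and that at $p=p_c$ the process $Y_t$ obeys an almost sure invariance
principle on the scale $\sqrt{t\log t}$.

The logarithm can be explained as follows. At $p_c$, a site belongs to a pocket of diameter about $r$
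with probability of order $r^{-2}$. A particle that enters such a pocket is at once carried a distance
of order $r$. Thus each dyadic scale $r\le\sqrt t$ should add a quantity of order $t$ to the variance
at time $t$. This reasoning gives only an upper bound. The particle may return to a pocket, different
pockets are dependent, and the displacements could cancel. We show that the cancellations affect only
the constant. A large pocket is a four-dimensional set, so the particle soon leaves it for good. This
allows us to attach an approximate corrector to each pocket, supported in a neighborhood of width
$(\log r)^C$. The errors made in this way are summable over the scales, while the energies of the
correctors add up to a logarithm.

In physics, this medium with $\varepsilon=0$ is known as the random superconducting network, and the
walk in it as the termite \cite{dG,BCHS}. The effective conductivity is expected to diverge like
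$(p_c-p)^{-s}$. The mean-field calculations of Straley \cite{Str} and Stephen \cite{Ste} give $s=0$,
which is understood as a logarithmic divergence and should apply for $d>6$. Rigorous bounds for random
networks near the threshold can be found in \cite[Ch.~11]{Ke} and \cite{CC}. For the opposite problem,
in which the walk is confined to a critical cluster, the mean-field exponents were proved by Kozma and
Nachmias \cite{KN1}. To our knowledge, neither the order of the divergence nor a scaling limit of the
critical termite had been obtained rigorously on $\Z^d$ for any $d\ge2$.

The homogenization theorems for perfectly conducting inclusions \cite{JKO,GG} and the invariance
principles for unbounded conductances \cite{BD,BS} concern media with finite effective diffusivity.
Gaussian limits with a logarithmic correction are known for the infinite horizon Lorentz gas \cite{SV}
and for a critically correlated incompressible drift \cite{ABK}. Closest to ours are the results of
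\cite{BRD,CGW} on long-range random conductances with the critical jump index. There, the long jumps
are built into the jump kernel. Here, they are produced by the critical geometry, and they are
available only from a sparse and strongly dependent set of sites.

Our proofs rest on the percolation estimates of \cite{AN,Ha,FH,KN2}. We also use several known
devices: the martingale approximation of \cite{KV,DFGW}, the forward-backward decomposition of
\cite{LZ}, Nash's argument \cite{Na}, the Efron--Stein inequality in the manner of \cite{GO}, and two
independent walks in one medium as in \cite{BoS}.

\section{Description of the limiting process. Formulation of the main results.} \label{descr}

We write $|x|$ for the supremum norm, $\la x\ra=1+|x|$, and $\Lambda_r=\{x\in\Z^d:|x|\le r\}$.
Distances and diameters refer to this norm. Let $D(x)$ be the pocket containing $x$, let $D=D(0)$, and
let $\varphi(x)$ be the center of mass of $D(x)$. Probability and expectation for the medium are
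denoted by $\PP$ and $\EE$. Define two symmetric Markov kernels on $\Z^d$ by
\[
Su(x)=\frac12u(x)+\frac1{4d}\sum_{y\sim x}u(y),\qquad \Pi u(x)=\frac1{|D(x)|}\sum_{y\in D(x)}u(y).
\]
Averaging $M$ over the fast motion gives the generator $\Pi M=2d(\Pi S-I)$, which acts on functions
that are constant on each pocket. On a pocket $A$,
\[
|A|\,\Pi Mu=\frac12\sum_{x\in A,\ y\notin A,\ y\sim x}(u(y)-u(x)).
\]
This is the lattice form of the boundary condition of \cite{FKW}, which balances the flux against the
volume of the pocket.

The process with this generator can be constructed as follows. Put $b_{-1}=0$. For $i\ge0$, let
$D_i=D(b_{i-1})$, choose $a_i$ uniformly in $D_i$, and choose $b_i$ according to $S(a_i,\cdot)$. Let
$N(t)$ be an independent Poisson process of rate $2d$, and set
\[
Y_t=\varphi(a_{N(t)}).
\]
The law of the process in a fixed medium is denoted by $\rP_\omega$, and its average over the medium
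by~$\rP$. The corresponding expectations are $\rE_\omega$ and $\rE$.

\begin{theorem}\label{mt1}
Let $d\ge11$ and $p=p_c$. There are a non-random function $s(t)$ and constants $c,C>0$, with
\[
c\log t\le s(t)\le C\log t\quad\text{for all large } t,
\]
such that the following holds for $\PP$-almost every $\omega$. Under $\rP_\omega$, the processes
$Y_{tu}/\sqrt{t\,s(t)}$, $u\ge0$, converge weakly in the Skorokhod space, as $t\to\infty$, to the
standard Brownian motion in $\mathbb{R}^d$.
\end{theorem}

A random function $f(x,\omega)$ on $\Z^d$ will be called a field if it is unchanged when $x$ and
$\omega$ are translated together. The effective diffusivity is
\begin{equation}\label{sigma}
\sigma(p,\varepsilon)=\inf_\chi\sum_{i=1}^d\EE\Big[(1+\varepsilon^{-1}\omega_{0e_i})
\big(\delta_{i1}+\chi(e_i)-\chi(0)\big)^2\Big],
\end{equation}
where $e_i$ are the coordinate vectors and $\chi$ ranges over the square integrable fields. For
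$\varepsilon>0$, the limiting covariance of $X^\varepsilon_t/\sqrt t$ is $\sigma(p,\varepsilon)I$
(see \cite{DFGW}). For $\varepsilon=0$, we require $x_1+\chi(x)$ to be constant on each pocket and
omit the term with $\varepsilon^{-1}$.

Let $\tau(x)=\PP_{p_c}(x\in D)$. We will use the estimate
\begin{equation}\label{twopoint}
c\la x\ra^{2-d}\le\tau(x)\le C\la x\ra^{2-d}.
\end{equation}
It is a theorem for $d\ge11$ \cite{Ha,FH}, and it is expected to hold for all $d\ge7$.

\begin{theorem}\label{mt2}
Let $d\ge11$ or, more generally, let $d\ge7$ and assume {\rm(\ref{twopoint})}. There are $c,C>0$ such
that
\[
c\log\Big(2+\frac1{p_c-p+\varepsilon}\Big)\le\sigma(p,\varepsilon)\le
C\log\Big(2+\frac1{p_c-p+\varepsilon}\Big)
\]
for all $0\le p\le p_c$ and $0\le\varepsilon\le1$ with $(p,\varepsilon)\ne(p_c,0)$.
\end{theorem}

We expect that $s(t)/\log t$ has a limit, but we do not prove this.

Let us list the facts from percolation theory that we need. They hold for $d\ge7$ under
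(\ref{twopoint}), for $p\le p_c$ and $r,r'\ge1$. Here and below, $c$ and $C$ are positive constants
that depend only on~$d$. By \cite{KN2} and monotonicity in $p$,
\begin{equation}\label{arm}
\PP(\diam D\ge r)\le Cr^{-2}.
\end{equation}
By the BK inequality (see \cite{Gr}), it follows that
\begin{equation}\label{bk}
\PP\big(D(x)\ne D(y),\ \diam D(x)\ge r,\ \diam D(y)\ge r'\big)\le C(rr')^{-2}.
\end{equation}
Summing the tree graph bound $\PP(x,y\in D)\le\sum_z\tau(z)\tau(x-z)\tau(y-z)$ of \cite{AN} over
$x,y\in\Lambda_r$ gives
\begin{equation}\label{vol}
\EE|D\cap\Lambda_r|^2\le Cr^6.
\end{equation}
Finally, (\ref{twopoint}) implies the triangle condition, and therefore, again by \cite{AN},
\begin{equation}\label{third}
\EE|D|^3\le3(\EE|D|)^5\le C(p_c-p)^{-5},\qquad p<p_c.
\end{equation}

\section{The theorem on the convergence of the processes} \label{conv}

This section is devoted to Theorem~\ref{mt1}. Unless stated otherwise, $d\ge11$ and $p=p_c$. We begin
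with some notation. Statements about scalar functions are applied to vectors and matrices coordinate
by coordinate.

For functions on $\Z^d$, put $(f,g)=\sum_xf(x)g(x)$. For fields, put $\EE f=\EE f(0)$,
$\la f,g\ra=\EE[f(0)g(0)]$ and $\|f\|^2=\la f,f\ra$. We will often use the mass transport identity
$\EE\sum_yF(0,y)=\EE\sum_yF(y,0)$, valid for translation covariant $F\ge0$. It shows that $S$ and
$\Pi$ are self-adjoint on fields and contract all $L^q$ norms. Moreover, $0\le S\le I$, and $\Pi$ is
the orthogonal projection onto the fields that are constant on pockets. Define
\[
\|f\|_{-1}^2=\sup_v\big(2\la f,v\ra-\la v,(I-S)v\ra\big)=\sum_{m\ge0}\la f,S^mf\ra.
\]
Let $G_m=\sum_{i<m}S^i$ and $G=\sum_{i\ge0}S^i$, so that $G(x,y)\le C\la x-y\ra^{2-d}$.

An edge field is a translation covariant random function $F(x,y)$, defined when $S(x,y)>0$. We put
$\bar F(x)=\sum_yS(x,y)F(x,y)$ and $\la F,F'\ra=\EE\sum_yS(0,y)F(0,y)F'(0,y)$, with the corresponding
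norm. If $\nabla f(x,y)=f(y)-f(x)$, then $\la\nabla f,\nabla v\ra=2\la(I-S)f,v\ra$. Let $\mathcal G$
be the closure of $\{\nabla v:\|v\|<\infty,\ \Pi v=v\}$.

Let $r_k=2^k$. A pocket is of class $k\ge0$ if its diameter lies in $[r_k,2r_k)$. Put
$\rho(x)=x-\varphi(x)$, and let $\rho_k$ be equal to $\rho$ on the pockets of class $k$ and to zero
elsewhere. By (\ref{arm}),
\begin{equation}\label{rho}
\Pi\rho_k=0,\qquad|\rho_k|\le2r_k,\qquad\|\rho_k\|\le C.
\end{equation}
Consider a translation covariant family $(f_A)$ of random functions on $\Z^d$, indexed by finite
sets~$A$. We call it {\it local, of class $k$ and range $R\ge1$}, if

(1) $f_A=0$ unless $A$ is a pocket of class $k$, and $|f_A|\le2r_k$;

(2) $f_A$ vanishes outside the $R$-neighborhood of $A$, and it depends only on the edges that have an
endpoint in this neighborhood.

The main step of the proof is the construction of the following approximate correctors.

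\begin{proposition}\label{mainpro}
There is $k_0$ such that, for each $k\ge k_0$, there is an $\mathbb{R}^d$-valued local family
$(\psi_A)$ of class $k$ and range $R_k=(k^{32}+2)^2$ with the following properties.

(a) The function $\psi_A-\rho\one_A$ is constant on each pocket, for every pocket $A$ of class $k$,
and $\sum_A|\psi_A|\le2r_k$.

(b) The family is covariant under the reflections and permutations of the coordinates.

(c) If $\psi_k=\sum_A\psi_A$, then the orthogonal projection $z_k$ of $\nabla\psi_k$ onto $\mathcal G$
satisfies $\|z_k\|\le Ck^{-2}$.
\end{proposition}

\proof
The lemmas that appear along the way are proved after the proof of Theorem~\ref{mt1}.

Write $r=r_k$, $R=R_k$ and $T=k^{32}$, and take $k_0$ so large that $T<r$ for all $k\ge k_0$. Let $B$
be the union of the pockets of diameter greater than $T$, and let $K=\one_{B^c}\Pi S$. The kernels
$SK^m$ are symmetric. Since $K\one\le\one_{B^c}$, induction on the number of terms gives
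\begin{equation}\label{sub}
\sum_{m\ge0}K^m\one_B\le1.
\end{equation}

Let $A$ be a pocket of class $k$, so that $A\subset B$, and let $a\in A$. Run the chain
$a_0,b_0,a_1,\dots$ from $a_0=a$. Stop it at the first of the points $b_0,\dots,b_T$ that lies in $B$,
or at $a_{T+1}$ if there is no such point. The law of the terminal point, restricted to the complement
of $A$, is
\[
\nu_a=K^{T+1}\delta_a+\one_{B\setminus A}\sum_{m=0}^TSK^m\delta_a.
\]
The two terms have disjoint supports. Hence $\sum_{a\in A}\nu_a\le1$ pointwise, by (\ref{sub}). By the
symmetry of $SK^m$, the total mass of $\nu_a$ is
\[
|\nu_a|=1-\sum_{m=0}^TSK^m\one_A(a).
\]
It is positive at a rightmost point of $A$, since the chain can move to the right at each step. Define
\[
c_A=\frac{\sum_{a\in A}|\nu_a|\,a}{\sum_{a\in A}|\nu_a|},\qquad g_A(x)=(x-c_A)\one_A(x),\qquad
\psi_A=\sum_{m=0}^TK^mg_A,\qquad q_A=\sum_{a\in A}g_A(a)\nu_a.
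\]
As $|g_A|\le2r$, property (a) follows from (\ref{sub}), and (b) is clear. One application of $K$ moves
mass by at most $T+1$. The edges with an endpoint within distance $T$ of $x$ determine whether
$x\in B$, and they determine $D(x)$ if $x\notin B$. Thus $(\psi_A)$ and $(q_A)$ are local, of class $k$
and range $R$.

We claim that
\begin{equation}\label{defect}
\Pi\big((I-S)\psi_A+q_A\big)=0.
\end{equation}
On $B^c$, this is the identity $\psi_A-K\psi_A+K^{T+1}g_A=0$. On $B\setminus A$, we have $\psi_A=0$
and $q_A=S\psi_A$. On $A$, we have $q_A=0$, and
\[
(\one_A,(I-S)\psi_A)=\Big(\one_A-\sum_{m=0}^TSK^m\one_A,\ g_A\Big)=\sum_{a\in A}|\nu_a|(a-c_A)=0.
\]
This proves (\ref{defect}). Let $q=\sum_Aq_A$. Then $\la\nabla\psi_k,\nabla v\ra=-2\la q,v\ra$ whenever
$\Pi v=v$. Consequently, $\EE q=0$ and
\begin{equation}\label{zq}
\|z_k\|\le\sqrt2\,\|q\|_{-1}.
\end{equation}
The next lemma reduces the last norm to the self-energy of a single pocket.

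\begin{lemma}\label{hminus}
Let $(f_A)$ be a local family of class $k$ and range $R$. Put $f=\sum_Af_A$ and
$\Delta(f)=\EE\big[|D|^{-1}(|f_D|,G|f_D|)\big]$. Then
\[
\|f-\EE f\|_{-1}^2\le2\Delta(f)+CR^{4d}r_k^{-1/10}\qquad\text{and}\qquad\Delta(f)\le CR^{3d}.
\]
In particular, $\|f-\EE f\|_{-1}\le CR^{2d}$.
\end{lemma}

To estimate $\Delta(q)$, we need to know that $A$ is thin, that $\nu_a$ is spread out, and that it does
not extend too far from $a$. Let $\beta=4+2/(d-3)$. Note that $\beta<d-2$ for $d\ge7$, and
$\beta\le17/4$ for $d\ge11$.

\begin{lemma}\label{thin}
If $d\ge7$, {\rm(\ref{twopoint})} holds, and $p\le p_c$, then, for all $r\ge1$ and $y\in\Z^d$,
\[
\PP(y\in D,\ \diam D\ge r)\le Cr^{-2}\la y\ra^{\beta-d}.
\]
\end{lemma}

\begin{lemma}\label{nash}
In every medium with finite pockets, the kernels $(\Pi S)^m$ and $(S\Pi)^m$ are bounded by
$C(m+1)^{-d/2}$.
\end{lemma}

\begin{lemma}\label{explore}
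Conditionally on a given set $A$ being a pocket of class $k$, for $a\in A$ and $\ell>0$, the
expectation of $\nu_a(B)$ is at most $C/T$, and that of $\nu_a(\{x:|x-a|>\ell\})$ is at most
$Ce^{-\ell/T}$.
\end{lemma}

We will also use an elementary bound. If $0\le\nu\le b$, $\sum_y\nu(y)\le N$, and $0<\alpha<d$, then
\begin{equation}\label{pot}
\sum_y\la x-y\ra^{-\alpha}\nu(y)\le CN(b/N)^{\alpha/d}.
\end{equation}
This is trivial if $N<b$. Otherwise, it follows by splitting the sum at $|x-y|=(N/b)^{1/d}$.

Take $\ell=T^{35/34}$ and write $\nu_a=\nu_a^1+\nu_a^2+\nu_a^3$. Here $\nu_a^3$ is the part at distance
greater than $\ell$ from $a$, while $\nu_a^1$ and $\nu_a^2$ are the remaining parts in $B^c$ and in
$B$, respectively. Since $G$ is positive definite, the Cauchy--Schwarz inequality and mass transport
give
\begin{equation}\label{three}
\Delta(q)\le12r^2\sum_{i=1}^3\EE\Big[\sum_{a\in D}(\nu_0^i,G\nu_a^i);\ D\text{ is of class }k\Big].
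\end{equation}
Let $N=|D\cap\Lambda_{4\ell}|$. By Lemma~\ref{thin}, $r^2\EE[N;\diam D\ge r]\le C\ell^{17/4}$. We
divide the terms in (\ref{three}) into four groups.

For $i=1,2$ and $|a|>4\ell$, we have $(\nu_0^i,G\nu_a^i)\le C\la a\ra^{2-d}$. By Lemma~\ref{thin},
these terms contribute at most $C\ell^{\beta+2-d}\le C\ell^{-4}$.

For $i=1$ and $|a|\le4\ell$, Lemma~\ref{nash} and (\ref{pot}) give $G\nu_a^1\le CT^{1-d/2}$. The
contribution is at most $C\ell^{17/4}T^{-9/2}=CT^{-1/8}$.

For $i=2$ and $|a|\le4\ell$, the sum of the measures $\nu_a^2$ is bounded by one and has mass at most
$N$. By (\ref{pot}), these terms add up to at most $C\nu_0(B)N^{2/d}$. We condition on $D$, apply
Lemma~\ref{explore}, and use $N^{2/d}\le\ell^{17/22}(1+N\ell^{-17/4})$ and (\ref{arm}). The
contribution is at most $CT^{-1}\ell^{17/22}=CT^{-9/44}$.

For $i=3$, we have $(\nu_0^3,G\nu_a^3)\le CR^d|\nu_0^3|\la a\ra^{2-d}$, because $\nu_a$ is supported
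within distance $R$ of $a$. By Lemmas~\ref{explore} and~\ref{thin}, the contribution is at most
$CR^d\exp(-T^{1/34})$.

Altogether, $\Delta(q)\le CT^{-1/8}=Ck^{-4}$. Property (c) now follows from (\ref{zq}) and
Lemma~\ref{hminus}.
\qed

\medskip
\noindent{\it Proof of Theorem~\ref{mt1}.}
The kernels $S$ and $\Pi$ are symmetric. By mass transport, the medium together with the path
$(a_0,b_0,\dots,a_{n-1},b_{n-1})$, considered up to translation, is therefore stationary under $\rP$,
and its law does not change when the path is read backwards. For an edge field $F$, put
\[
W_m(F)=\sum_{i<m}F(a_i,b_i),\qquad\widehat W_m(F)=\sum_{i<m}\Pi\bar F(D_i).
\]
If $F$ is integrable, both sums are $O(m)$ almost surely, by Birkhoff's theorem. Their difference is a
martingale for the filtration generated by $\omega$ and $a_i,b_i$, $i<m$. If $h$ is antisymmetric,
then $\la h,\nabla v\ra=-2\la\bar h,v\ra$. If, in addition, $h$ is orthogonal to $\mathcal G$, then
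$\Pi\bar h=0$, and $W_m(h)$ is a martingale under $\rP_\omega$ for almost every $\omega$.

For $k\ge k_0$, let $h_k=\nabla\psi_k-z_k$ and $v_k=\psi_k-\rho_k$. By Proposition~\ref{mainpro},
\begin{equation}\label{hodge}
\nabla\rho_k=h_k+z_k-\nabla v_k,\qquad h_k\perp\mathcal G,\qquad\Pi v_k=v_k,\qquad|v_k|\le4r_k,
\end{equation}
and $Z=\sum_{k\ge k_0}|z_k|$ satisfies $\|Z\|<\infty$.

\medskip
{\it The normalization.} Define the edge fields
\[
\Gamma_k=\sum_{A\text{ of class }k}\nabla\psi_A\otimes\nabla\psi_A,\qquad
\Xi=\sum_{A\ne A'}|\nabla\psi_A||\nabla\psi_{A'}|,
\]
where $A$ and $A'$ in the last sum run over the pockets of all classes $k\ge k_0$. By (\ref{bk}),
\[
\EE\bar\Xi\le C\Big(\sum_{k\ge k_0}R_k^d\,r_k^{-1}\Big)^2<\infty.
\]
By symmetry, $\EE\bar\Gamma_k=\gamma_kI$ for some $\gamma_k\ge0$. Put $s_j=\sum_{k=k_0}^j\gamma_k$. By
(\ref{hodge}), $h_k$ is an orthogonal projection of $\nabla\rho_k$. Hence
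$\|\nabla\psi_k\|\le\|\nabla\rho_k\|+\|z_k\|\le C$, and
$\gamma_k\le\|\nabla\psi_k\|^2+\EE\bar\Xi\le C$. The lower bound on $s_j$ comes from the following
lemma, whose proof is given in Section~\ref{effective}.

\begin{lemma}\label{polar}
Let $d\ge7$, assume {\rm(\ref{twopoint})}, and let $p\le p_c$. Let $\zeta_j$ be the first coordinate of
$\rho_0+\dots+\rho_j$. There is $j_0=j_0(d)$ such that, for $j\ge j_0$, we have
$\|\zeta_j\|_{-1}^2\le Cj$. If, in addition, $(p_c-p)r_j^d\le1$, then $\|\zeta_j\|^2\ge cj$.
\end{lemma}

Let $\Psi_j$ be the first coordinate of $\psi_{k_0}+\dots+\psi_j$. Since $\Pi\zeta_j=0$ and
$\Pi v_k=v_k$, for large $j$ we have
\[
cj\le\|\zeta_j\|^2-C\le\la\zeta_j,\Psi_j\ra\le\|\zeta_j\|_{-1}\|\nabla\Psi_j\|
\le C\sqrt j\,(s_j+\EE\bar\Xi)^{1/2}.
\]
Thus, for large $j$,
\begin{equation}\label{sj}
cj\le s_j\le Cj,\qquad 0\le s_{j+1}-s_j\le C.
\end{equation}

\medskip
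{\it Reduction to a martingale.} Let $n=4^j$, with $j$ large. Let $k_-$ be the largest $k$ with
$r_kR_k^{2d}\le2^j$, and $k_+$ the smallest $k$ with $r_k\ge2^jj^{1/3}$. Then $k_-\le j\le k_+$ and
$k_+-k_-=O(\log j)$. We need two more lemmas.

\begin{lemma}\label{large}
For almost every $\omega$, we have $\rP_\omega(\max_{i\le n}\diam D_i\ge2^jj^{1/3})\to0$ as
$j\to\infty$.
\end{lemma}

\begin{lemma}\label{sums}
(a) For a square integrable edge field $F$, the variances of $W_m(F)$ and $\widehat W_m(F)$ under $\rP$
are at most $Cm(\|F\|^2+\|\bar F-\EE\bar F\|_{-1}^2)$.

(b) Let $w_j$ be antisymmetric square integrable edge fields. Suppose that, $\rP$-almost surely,
$W_n(w_j^2)+\widehat W_{n+1}(w_j^2)=O(nj^{9/10})$. Then $\max_{m\le n}|W_m(w_j)|=o(\sqrt{nj})$,
$\rP$-almost surely.
\end{lemma}

Let $h$, $z$, $v$ and $\psi$ be the sums of $h_k$, $z_k$, $v_k$ and $\psi_k$ over $k_0\le k\le k_-$.
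Put
\[
w_j(x,y)=y-x-\sum_{k<k_0}\nabla\rho_k(x,y)-z(x,y),\qquad w_j'=\sum_{k_-<k\le k_+}\nabla\rho_k.
\]
Observe that $\varphi(a_{i+1})-\varphi(a_i)=b_i-a_i-\nabla\rho(a_i,b_i)$. Outside the event of
Lemma~\ref{large}, (\ref{hodge}) therefore gives
\begin{equation}\label{decomp}
\varphi(a_m)-\varphi(a_0)=-W_m(h)+W_m(w_j)-W_m(w_j')+v(D_m)-v(D_0),\qquad m\le n.
\end{equation}
Let us check that, almost surely, all the terms on the right except the first are $o(\sqrt{nj})$,
uniformly in $m\le n$. We have $|v|\le C\sqrt n$. Since $|w_j|\le C+Z$, Lemma~\ref{sums}(b) applies to
$w_j$, by Birkhoff's theorem.

To treat $w_j'$, let $U(x)=r_k^2$ if $D(x)$ is of class $k\in(k_-,k_+]$, and $U(x)=0$ otherwise. Then
$|w_j'|^2\le8F$, where $F(x,y)=U(x)+U(y)$ and $\bar F=U+SU$. By (\ref{arm}), $\EE U\le C\log j$ and
$\|U\|\le Cr_{k_+}$. Applying Lemma~\ref{hminus} to the families $r_k\one_A$, which have range one, we
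get $\|U-\EE U\|_{-1}\le Cr_{k_+}$. By Lemma~\ref{sums}(a), the sum $W_n(F)+\widehat W_{n+1}(F)$ has
mean $O(n\log j)$ and variance $O(n^2j^{2/3})$. It exceeds $nj^{9/10}$ with probability
$O(j^{-17/15})$. By the Borel--Cantelli lemma, Lemma~\ref{sums}(b) applies to $w_j'$ as well.

\medskip
{\it Convergence of the martingale.} The field $\bar\Gamma_k/(8r_k)$ is the sum of a local family of
class $k$ and range $R_k+1$. Also, $\|\Gamma_k\|^2\le CR_k^dr_k^2$, by (\ref{arm}) and
Proposition~\ref{mainpro}(a). By Lemmas~\ref{hminus} and~\ref{sums}(a), the standard deviation of
$W_m(\Gamma_k)$ is at most $C\sqrt n\,r_kR_k^{2d}$ for $m\le n$. The sum of these bounds over
$k\le k_-$ is at most $Cn$.

Fix a rational $u\in[0,1]$ and let $m=\lfloor un\rfloor$. The Chebyshev inequality, the
Borel--Cantelli lemma, and (\ref{sj}) show that, almost surely,
\[
\sum_{k=k_0}^{k_-}W_m(\Gamma_k)=ms_{k_-}I+o(nj)=un\,s_jI+o(nj).
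\]
The left hand side differs from $W_m(\nabla\psi\otimes\nabla\psi)$ by at most $W_n(\Xi)=O(n)$. Since
$h=\nabla\psi-z$ and $W_n(Z^2)=O(n)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{bracket}
W_{\lfloor un\rfloor}(h\otimes h)/(ns_j)\to uI\quad\text{almost surely}.
\end{equation}
By monotonicity, this extends to all $u\in[0,1]$.

Next, $|h|\le C\sqrt n+Z$. The pointwise ergodic theorem for the $L^1$--$L^\infty$ contraction $\Pi S$
shows that $\rE_\omega W_n(Z^2)=O(n)$ for almost every $\omega$. Therefore,
\begin{equation}\label{jumps}
\rE_\omega\max_{i<n}|h(a_i,b_i)|=O(\sqrt n)=o(\sqrt{ns_j}).
\end{equation}
A sequence of martingales starting at zero converges weakly to the standard Brownian motion if the
quadratic covariations tend to $uI$ in probability and the expected largest jumps tend to zero
\cite[Theorem~7.1.4]{EK}. By (\ref{decomp})--(\ref{jumps}), for almost every $\omega$, the processes
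$\varphi(a_{\lfloor un\rfloor})/\sqrt{ns_j}$, $0\le u\le1$, converge to the standard Brownian motion
under $\rP_\omega$.

Finally, put $s(t)=2d\,s_{\lfloor\log_4t\rfloor}$. Given $u_0>0$, let $j=j(t)$ be the smallest integer
with $4^j\ge4du_0t$. Then $N(tu)/t\to2du$ uniformly on $[0,u_0]$, and $s(t)/s_j\to2d$ by (\ref{sj}).
Every sequence $t\to\infty$ has a subsequence along which $t/4^j$ has a positive limit. Along it, the
required convergence on $[0,u_0]$ follows from the previous paragraph and Brownian scaling.
\qed

\medskip
We now turn to the proofs of the lemmas.

\medskip
\noindent{\it Proof of Lemma~\ref{thin}.}
If $r<32$ or $|y|\ge r/8$, the bound follows from (\ref{twopoint}). Otherwise, consider an open
self-avoiding path from $0$ to $y$. The pocket contains a point $x$ with $|x|\ge r/2$.

If the path stays in $\Lambda_{r/4}$, follow an open path from $x$ until it first meets this path, at a
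point $z$. Then $z$ is joined by edge-disjoint open paths to $0$, to $y$, and to a point at distance at
least $r/4$. By the BK inequality and (\ref{arm}), this has probability at most
$Cr^{-2}\sum_z\tau(z)\tau(y-z)\le Cr^{-2}\la y\ra^{4-d}$.

If the path leaves $\Lambda_{r/4}$, it passes through a point $z$ with $|z|=\lfloor r/4\rfloor$.
Summing $\tau(z)\tau(y-z)$ over such $z$ bounds the probability by $Cr^{3-d}$. It is also at most
$C\la y\ra^{2-d}$. The geometric mean of these bounds, with the weight $2/(d-3)$ on the first, is
$Cr^{-2}\la y\ra^{\beta-d}$.
\qed

\medskip
\noindent{\it Proof of Lemma~\ref{hminus}.}
Write $r=r_k$. If $|x-a|\le R$ and $|x'-a'|\le R$, then $G(x,x')\le CR^d\la a-a'\ra^{2-d}$. Hence
\[
(|f_A|,G|f_A|)\le CR^{3d}r^2\sum_{a,a'\in A}\la a-a'\ra^{2-d}.
\]
Mass transport and Lemma~\ref{thin} give $\Delta(f)\le CR^{3d}$.

Let $m=\lceil r^{9/5}\rceil$, and write $f-\EE f=(I-S^m)f+S^m(f-\EE f)$. Since $I-S^m=(I-S)G_m$,
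\[
\|(I-S^m)f\|_{-1}^2=\sum_y(G_m-G_mS^m)(0,y)\ \EE\sum_{A,A'}f_A(0)f_{A'}(y).
\]
The kernels $G_m$ and $G_mS^m$ lie between $0$ and $G$, and each has total mass $m$. By mass transport,
the terms with $A=A'$ contribute at most $\Delta(f)$. By (\ref{bk}), the other terms contribute at most
$Cm\,r^2R^{2d}r^{-4}\le CR^{2d}r^{-1/5}$.

For the second part, let $\partial_ef$ be the change in $f$ when the edge $e$ is resampled. The
function $f_A$ can change only if $A$ is within distance $R$ of $e$ and is a pocket of class $k$ before
or after the resampling. Since $\sum_x|f_A(x)|\le CrR^d|A|$, we get from (\ref{vol}) that
\[
\EE\Big(\sum_x|\partial_ef(x)|\Big)^2\le Cr^2R^{4d}\,\EE[|D|^2;\diam D<2r]\le CR^{4d}r^8.
\]
The variable $S^if(0)$ depends on finitely many edges. We use the Efron--Stein inequality, translation
invariance, and the bound $\sum_xS^i(0,x)^2\le Ci^{-d/2}$ to obtain
\[
\|S^i(f-\EE f)\|^2\le\sum_e\EE\big(S^i\partial_ef(0)\big)^2
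=\sum_{l=1}^d\EE\sum_x\big(S^i\partial_{\{0,e_l\}}f(x)\big)^2\le CR^{4d}r^8i^{-d/2}.
\]
Since $d\ge11$, it follows that
\[
\|S^m(f-\EE f)\|_{-1}^2\le2\sum_{i\ge m}\|S^i(f-\EE f)\|^2\le CR^{4d}r^8m^{-9/2}\le CR^{4d}r^{-1/10}.
\]
The two estimates together prove the lemma.
\qed

\medskip
\noindent{\it Proof of Lemma~\ref{nash}.}
Let $f_m=(\Pi S)^m\delta_x$ and $u_m=(f_m,f_m)$. Each $f_m$ is a probability distribution. Since $\Pi$
is a contraction and $S^2\le S$, the Nash inequality on $\Z^d$ gives
\[
u_{m+1}\le u_m-(f_m,(I-S)f_m)\le u_m-cu_m^{1+2/d}.
\]
Hence $(\Pi S)^m$ maps $\ell^1$ to $\ell^2$ with norm at most $C(m+1)^{-d/4}$. The same is true of its
adjoint $(S\Pi)^m=S(\Pi S)^{m-1}\Pi$. By duality, both operators satisfy this bound from $\ell^2$ to
$\ell^\infty$. It remains to compose two powers of order $m/2$.
\qed

\medskip
The next two proofs use the following observation. Condition on finitely many given sets being
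pockets, and on initial segments of one or two independent paths, all of whose uniform choices were
made in these pockets. The probability of such segments depends on the medium only through these
pockets. Therefore, the edges that do not touch them are still independent and open with probability
$p$. All the other pockets are the clusters formed by these edges, so the probability of an increasing
event for those clusters is at most its probability in the whole lattice.

\medskip
\noindent{\it Proof of Lemma~\ref{explore}.}
For $0\le m\le T$, let $\xi_m=\diam D(b_m)$ if the chain has not been stopped before reaching $b_m$,
and $b_m$ belongs neither to $A$ nor to a pocket visited earlier. Otherwise, let $\xi_m=0$. By the
observation above, the conditional law of $\xi_m$ given the past is stochastically dominated by the law
of $\diam D$.

If the chain stops in $B\setminus A$, then $\xi_m>T$ for some $m$. By (\ref{arm}), this has probability
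at most $C(T+1)T^{-2}$.

Each new pocket is adjacent to $a$ or to an earlier pocket other than $A$. Hence the terminal point is
within distance $\sum_{m=0}^T(1+\min(\xi_m,T))$ of $a$. Since $\EE\diam D\le C$, the conditional
expectation of $\exp((1+\min(\xi_m,T))/T)$ is at most $1+C/T$. The product of these variables has
bounded expectation, and the second claim follows from the Markov inequality.
\qed

\medskip
\noindent{\it Proof of Lemma~\ref{large}.}
Let $r=2^jj^{1/3}$, and let $\pi_j(\omega)$ be the probability in question. By (\ref{bk}) and
Lemma~\ref{thin},
\[
\Theta(y):=\PP(\diam D\ge r,\ \diam D(y)\ge r)\le Cr^{-4}+Cr^{-2}\la y\ra^{\beta-d}.
\]
Take two independent copies of the chain in the same medium, and mark the second by primes. For fixed
$i,i'\le n$, consider the event that $D_i$ and $D'_{i'}$ are their first pockets of diameter at
least~$r$. Condition on the paths up to $b_{i-1}$ and $b'_{i'-1}$, and on the pockets
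$D_0,\dots,D_{i-1}$ and $D'_0,\dots,D'_{i'-1}$. On this event, $D_i$ and $D'_{i'}$ differ from all of
these pockets. The conditional probability is therefore at most $\Theta(b_{i-1}-b'_{i'-1})$.

Under $\rP_\omega$, the law of $b_{i-1}$ is $(S\Pi)^i\delta_0$. By Lemma~\ref{nash} and (\ref{pot}),
\[
\rE_\omega\la b_{i-1}-b'_{i'-1}\ra^{\beta-d}\le C(1+\max(i,i'))^{(\beta-d)/2}.
\]
This is summable over $i$ and $i'$, because $d-\beta>4$. Thus
$\EE\pi_j^2\le Cn^2r^{-4}+Cr^{-2}\le Cj^{-4/3}$, and $\sum_j\pi_j^2<\infty$ almost surely.
\qed

\medskip
\noindent{\it Proof of Lemma~\ref{sums}.}
(a) The martingale $W_m(F)-\widehat W_m(F)$ has variance at most $m\|F\|^2$. Put
$g=\Pi\bar F-\EE\bar F$. The operator $\Pi S\Pi$ is non-negative, so the variance of $\widehat W_m(F)$
is at most
\[
2m\sum_{i\ge0}\la g,(\Pi S\Pi)^ig\ra=2m\sup_{v=\Pi v}\big(2\la g,v\ra-\la v,(I-S)v\ra\big)
\le2m\|\bar F-\EE\bar F\|_{-1}^2.
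\]

(b) Write $w=w_j$, $g=\Pi\bar w$, and $V=W_n(w^2)+\widehat W_{n+1}(w^2)$. By Jensen's inequality,
$\sum_{i\le n}g(D_i)^2\le V$. Put $\alpha_i=w(a_i,b_i)-g(D_i)$ and $\alpha_i^*=w(a_i,b_i)+g(D_{i+1})$.
Then
\begin{equation}\label{lz}
2W_m(w)=\sum_{i<m}\alpha_i+\sum_{i<m}\alpha_i^*+g(D_0)-g(D_m).
\end{equation}
The $\alpha_i$ are martingale differences. Let $Q_m$ be the sum, over $i<m$, of their squares and their
conditional variances, so that $Q_n\le3V$. As in \cite{BT}, the inequality
$e^{x-x^2/2}\le1+x+x^2/2$ shows that $\exp(\lambda\sum_{i<m}\alpha_i-\lambda^2Q_m/2)$ is a
supermartingale for each real $\lambda$. The maximal inequality with $\lambda=\pm x/(3y)$ gives
\[
\rP\Big(\max_{m\le n}\Big|\sum_{i<m}\alpha_i\Big|\ge x,\ V\le y\Big)\le2e^{-x^2/(6y)}.
\]
Reading the path backwards preserves $V$ and turns $\alpha_i$ into $-\alpha^*_{n-1-i}$. Hence the same
bound holds for the sums $\sum_{m\le i<n}\alpha_i^*$. The second sum in (\ref{lz}) is a difference of
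two such sums. Take $y=nj^{19/20}$ and $x=\delta\sqrt{nj}$. The resulting probabilities are summable in
$j$ for every $\delta>0$, and almost surely $V\le y$ for all large $j$. The claim follows from
(\ref{lz}) and the Borel--Cantelli lemma.
\qed

\section{The effective diffusivity near the threshold} \label{effective}

In this section, $d\ge7$, $p\le p_c$, and (\ref{twopoint}) is assumed. We first deduce
Theorem~\ref{mt2} from Lemma~\ref{polar}, and then prove the lemma. Of the results of
Section~\ref{conv}, its proof uses only Lemma~\ref{thin}.

\medskip
\noindent{\it Proof of Theorem~\ref{mt2}.}
Let $J(\chi)$ be the expression minimized in (\ref{sigma}), and let $\delta=p_c-p+\varepsilon$. The
fields $\rho_k$ have disjoint supports, so $\|\zeta_j\|^2\le C(j+1)$ by (\ref{rho}).

If $\varepsilon\ge\delta/2$, take $\chi=-\zeta_j$, where $j\ge0$ is the smallest integer with
$4^j\ge1/\varepsilon$. The function $x_1+\chi(x)$ is constant on the pockets of diameter less than
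$2r_j$, and it equals $x_1$ on the others. By (\ref{arm}),
\[
J(\chi)\le C(1+\|\zeta_j\|^2)+C\varepsilon^{-1}r_j^{-2}\le C\log(2+1/\delta).
\]
If $p_c-p\ge\delta/2$, take for $-\chi$ the first coordinate of $\rho$. For every $j$,
\[
J(\chi)\le C\big(1+\|\zeta_j\|^2+\EE[|D|^2;|D|\ge r_j]\big)\le C(j+1)+Cr_j^{-1}\EE|D|^3.
\]
By (\ref{third}), the choice of $r_j$ of order $(p_c-p)^{-5}$ gives the upper bound in this case too.

For the lower bound, let $\chi$ be any competitor, and put $\Phi(x)=x_1+\chi(x)$. The increments of
$\chi$ have mean zero, so $J(\chi)\ge1+\la\chi,(I-S)\chi\ra$. In particular, we may assume that
$\delta$ is small. Let $j$ be the largest integer with $r_j^{2d}\delta\le1$.

On a pocket of diameter less than $2r_j$, the functions $\chi+\zeta_j$ and $\Phi$ differ by a constant.
If $D$ is such a pocket, then $|(I-\Pi)(\chi+\zeta_j)(0)|$ is at most the sum of $|\Phi(y)-\Phi(x)|$
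over the open edges in $\Lambda_{2r_j}$. This sum has $L^2$ norm at most
$Cr_j^d\sqrt{\varepsilon J(\chi)}\le C\sqrt{J(\chi)}$. Since $\Pi\zeta_j=0$, Lemma~\ref{polar} gives
\[
cj\le\|\zeta_j\|^2=\la\zeta_j,(I-\Pi)(\chi+\zeta_j)\ra-\la\zeta_j,\chi\ra
\le\big(C\|\zeta_j\|+\|\zeta_j\|_{-1}\big)\sqrt{J(\chi)}\le C\sqrt{j\,J(\chi)}.
\]
Thus $J(\chi)\ge cj$, and $j$ is of order $\log(1/\delta)$.
\qed

\medskip
\noindent{\it Proof of Lemma~\ref{polar}.}
Here $\rho$ and $\rho_k$ stand for the first coordinates of these fields.

We start with the lower bound for $p=p_c$. Let $N=|D\cap(\Lambda_{2r}\setminus\Lambda_r)|$ and
$E=\{r\le\diam D<\kappa r\}$. By (\ref{twopoint}), $\EE N\ge cr^2$. By (\ref{arm}), (\ref{vol}) and
the Cauchy--Schwarz inequality, $\EE[N;\diam D\ge\kappa r]\le Cr^2/\kappa$. Fix $\kappa$ so large that
$\EE[N;E]\ge cr^2/2$. Using (\ref{vol}) again, we get
\[
\EE\big[N/|D|;E\big]\ge\frac{\EE[N;E]^2}{\EE[|D|^2;E]}\ge cr^{-2}.
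\]
We have $|D|^{-1}\sum_{y\in D}y_1^2=\rho(0)^2+|D|^{-1}\sum_{y\in D}\rho(y)^2$. By mass transport, the
two terms on the right have the same expectation on $E$. By symmetry,
\[
2d\,\EE[\rho(0)^2;E]=\EE\Big[|D|^{-1}\sum_{y\in D}(y_1^2+\dots+y_d^2);E\Big]
\ge r^2\,\EE\big[N/|D|;E\big]\ge c.
\]
Summing over $r=1,\kappa,\kappa^2,\dots$ gives $\|\zeta_j\|^2\ge cj$ for large $j$. A pocket of
diameter less than $2r_j$ has at most $Cr_j^d$ open edges. When $p_c$ is replaced by $p$, its
probability is multiplied by at least $(p/p_c)^{Cr_j^d}$. This factor is bounded below if
$(p_c-p)r_j^d\le1$ and $j$ is large, which proves the lower bound.

For the upper bound, put $m_k=r_k^2$ and write
\[
\zeta_j=\zeta'+\zeta'',\qquad\zeta'=\sum_{k\le j}(I-S^{m_k})\rho_k,\qquad
\zeta''=\sum_{k\le j}S^{m_k}\rho_k.
\]
Since $I-S^m=(I-S)G_m$,
\[
\|\zeta'\|_{-1}^2\le2\sum_{k\le l\le j}\ \sum_y\big|G_{m_k}(I-S^{m_l})(0,y)\big|\
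\EE|\rho_k(0)\rho_l(y)|.
\]
The kernel here is bounded in absolute value by $G$, and its $\ell^1$ norm is at most $2m_k$. The event
$y\in D$ matters only for $k=l$, and it contributes at most $C$ for each $k$, by Lemma~\ref{thin}. By
(\ref{bk}), the event $y\notin D$ contributes at most $Cm_k/(r_kr_l)=Cr_k/r_l$ for each pair. Hence
$\|\zeta'\|_{-1}^2\le Cj$.

To estimate $\zeta''$, let $c_k(y)=\EE[\rho_k(0)\rho_k(y)]$. The variable $\rho_k(0)$ has mean zero and
depends only on the edges within distance $Cr_k$ of the origin. Thus $c_k(y)=0$ for $|y|>Cr_k$, and, by
(\ref{twopoint}) and (\ref{bk}),
\[
\sum_y|c_k(y)|\le Cr_k^2\sum_{|y|\le Cr_k}\big(\tau(y)+r_k^{-4}\big)\le Cr_k^{d-2}.
\]
Moreover, $\sum_yc_k(y)=0$. Indeed, $\rho_k$ sums to zero over each pocket. Its sum over a large box
therefore depends only on the edges near the boundary of the box, and is independent of $\rho_k(0)$.
The Fourier representation of $S^{2i}$ gives $|S^{2i}(0,y)-S^{2i}(0,0)|\le C|y|^2i^{-d/2-1}$ for
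$i\ge1$. Consequently,
\[
\|S^i\rho_k\|^2=\sum_yc_k(y)\big(S^{2i}(0,y)-S^{2i}(0,0)\big)\le Cr_k^d\,i^{-d/2-1}.
\]
Summing separately over $r_k^2\le i$ and $r_k^2>i$, we obtain, for $i\ge0$,
\[
\|S^i\zeta''\|\le C\sum_{k\le j}r_k^{d/2}(i+r_k^2)^{-d/4-1/2}
\le\frac C{\sqrt{i+1}}\min\Big(1,\frac{r_j^2}{i+1}\Big)^{d/4}.
\]
It follows that $\|\zeta''\|_{-1}^2\le2\sum_{i\ge0}\|S^i\zeta''\|^2\le Cj$.
\qed

\end{document}
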